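\documentclass[12pt]{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pp}{\mathfrak p}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ai}{\mathcal A}
\newcommand{\tK}{\widetilde K}
\newcommand{\fall}[2]{#1^{\underline{#2}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Induced representations and Pfaffian processes]
{Induced representations of the symmetric group, Pfaffian point processes, and edge universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a subgroup of the symmetric group $S(n)$, let $\tau$ be any representation of $K$, and let $\lambda$ be the Young diagram of a random irreducible constituent of the induced representation. We determine all limit laws of the longest rows of $\lambda$. The only assumption is that every set whose alternating group lies in $K$ has $o(\sqrt n)$ points. The limits are mixtures of the Airy process and of two one-parameter families of Pfaffian processes, which end at the Tracy--Widom classes $\beta=1$ and $\beta=4$. A limit other than the Airy process requires $K$ to contain the commutator subgroup of a hyperoctahedral group on all but $O(n^{5/6})$ points. For homogeneous spaces this condition is also sufficient. We deduce Tracy--Widom fluctuations for plethysms and for permutations of multisets. The same method gives them for Kronecker products.
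\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Every representation of the symmetric group $S(n)$ defines a random Young diagram: one chooses an isotypic component with probability proportional to its dimension. The regular representation gives the Plancherel measure. Its longest rows behave like the largest eigenvalues of a random Hermitian matrix, that is, they converge to the Airy point process of the symmetry class $\beta=2$. This is due to Baik, Deift and Johansson \cite{BDJ}, Okounkov \cite{Ok}, Borodin, Okounkov and Olshanski \cite{BOO}, and Johansson \cite{Jo}.

The classes $\beta=1$ and $\beta=4$ appear when the regular representation is replaced by one induced from the hyperoctahedral group $H(m)\subset S(2m)$, see Baik and Rains \cite{BR}. The resulting measures are the limits, as $z,z'\to\infty$, of the $z$-measures with Jack parameters $1/2$ and $2$. Strahov \cite{St} set out to find Pfaffian point processes in the harmonic analysis on symmetric groups, and proved that these $z$-measures provide them. Edge limits for other Jack parameters are studied by Guionnet and Huang \cite{GH} and by Xu \cite{Xu}.

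These works rely on explicit formulae for the weights. For a general subgroup $K\subset S(n)$ there are no comparable formulae. Already for wreath products the multiplicities are plethysm coefficients. Biane \cite{Bi} and \'Sniady \cite{Sn} found limit shapes and global fluctuations for wide classes of representations, but their results do not reach the scale on which individual rows fluctuate. The closest result for general subgroups that we know is due to Kempe, Pyber and Shalev \cite{KPS}. If the least number of points moved by a nontrivial element of $K$ tends to infinity, then the measure defined by $L^2(S(n)/K)$ is close to the Plancherel measure in total variation. This hypothesis excludes Young subgroups, wreath products of symmetric groups, and the Pfaffian examples above.

In this paper we ask which subgroups produce Pfaffian statistics at the edge, and whether any other statistics can occur. Theorem \ref{Main} answers both questions for an arbitrary representation of a subgroup $K$. We only require that the sets whose alternating groups lie in $K$ have size $o(\sqrt n)$, and the order $\sqrt n$ cannot be increased. The hyperoctahedral group turns out to be the only source of limits other than the Airy process. The possible limits are the three classical symmetry classes, the transitions from $\beta=1$ and $\beta=4$ to $\beta=2$, and their mixtures. Thus Dyson's threefold way has a counterpart for induced representations of $S(n)$.

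\section{Definitions and the main result}

\subsection{Measures on partitions defined by representations}
We follow the notation of Macdonald \cite{Mac}. All representations are complex, finite-dimensional and nonzero. We write $\widehat V$ for the character of $V$ divided by $\dim V$, and $\pi^\lambda$ for the irreducible representation of $S(n)$ with diagram $\lambda$. A representation $V$ of $S(n)$ defines the probability measure
$$
M_V(\lambda)=\frac{\dim\operatorname{Hom}_{S(n)}(\pi^\lambda,V)\,\dim\lambda}{\dim V}.
$$
Throughout the paper
$$
\ep=n^{-1/6},\qquad \fall{x}{k}=x(x-1)\cdots(x-k+1).
$$

The group $H(m)=\mathbb Z_2^m\rtimes S(m)$ is the stabilizer in $S(2m)$ of a partition into $m$ pairs. Its commutator subgroup $H(m)'$ is the semidirect product of the even sign changes and the alternating group $A(m)$. For $2m\le n$ both are subgroups of $S(n)$, and their conjugates are called \emph{copies}.

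Let $\delta$ be the restriction to $H(m)$ of the sign character of $S(2m)$. By \cite[VII.2]{Mac},
$$
\Ind_{H(m)}^{S(2m)}1=\bigoplus_{|\mu|=m}\pi^{2\mu},\qquad
\Ind_{H(m)}^{S(2m)}\delta=\bigoplus_{|\mu|=m}\pi^{\mu\cup\mu}.
$$
The corresponding laws of $\mu$ are the measures $M^{(m)}_{\infty,\infty,\theta}$ of \cite{St}, with $\theta=1/2$ and $\theta=2$ respectively.

\subsection{The limit processes}
Let $\PP$ be the compact space of pairs $\pp=(\sigma,s)$, where $\sigma=\pm$ and $s\in[0,\infty]$, and where the two points with $s=\infty$ are identified. For $z,w\in\mathbb C^l$ set $\Psi_\infty=1$ and
\begin{align*}
\Psi_{+,s}&=\frac{\prod_{i,j}(s+z_i+w_j)}{\prod_{i<j}(s+z_i+z_j)\prod_{i\le j}(s+w_i+w_j)},\\
\Psi_{-,s}&=\frac{\prod_{i,j}(s+z_i+w_j)}{\prod_{i\le j}(s+z_i+z_j)\prod_{i<j}(s+w_i+w_j)}.
\end{align*}
For $t_1,\dots,t_l>0$ define
\begin{equation}\label{I}
I_\pp(t_1,\dots,t_l)=\int\det\Bigl[\frac1{z_i-w_j}\Bigr]_{i,j=1}^l\Psi_\pp
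\prod_{j=1}^l e^{(z_j^3-w_j^3)/3}\frac{d\zeta_j}{2\pi i}.
\end{equation}
Here $z_j=\zeta_j+t_j/2$, $w_j=\zeta_j-t_j/2$, and the $\zeta_j$ run upwards along vertical lines such that
\begin{equation}\label{nest}
0<\re w_1<\re z_1<\re w_2<\dots<\re z_l .
\end{equation}
Since $(z_j^3-w_j^3)/3=t_j\zeta_j^2+t_j^3/12$, the integral converges absolutely. It does not depend on the choice of the lines, and it is continuous in $\pp$.

\begin{prop}\label{Exist}
For each $\pp\in\PP$ there is a unique law $\Ai_\pp$ of a random real sequence $X_1\ge X_2\ge\dots$ such that
$$
\E\prod_{j=1}^l\sum_{i\ge1}e^{t_jX_i}=I_\pp(t_1,\dots,t_l)
$$
for all $l$ and all $t_1,\dots,t_l>0$. If $(n-2m)/n^{5/6}\to s$ and $\lambda$ has law $M_V$, then $\bigl(\ep(\lambda_i-2\sqrt n)\bigr)_{i\ge1}$ converges in law to $\Ai_{+,s}$ for $V=\Ind_{H(m)}^{S(n)}1$, and to $\Ai_{-,s}$ for $V=\Ind_{H(m)}^{S(n)}\delta$.
\end{prop}

Convergence of sequences always refers to the product topology of $\R^\infty$. The case $m=0$ shows that $\Ai_\infty$ is the Airy point process, whose first point has the Tracy--Widom law $F_2$. The case $n=2m$ shows that $\Ai_{+,0}$ and $\Ai_{-,0}$ are the edge limits of the two measures of Section 2.1. By \cite{BR} their first points have the Tracy--Widom laws $F_1$ and $F_4$, in the normalization of that paper.

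\subsection{Clusters, the defect, and the centering}\label{Centering}
Let $K\subset S(n)$. A \emph{cluster} of $K$ is a maximal set $\Delta$ of at least three points whose alternating group $A(\Delta)$ lies in $K$. Two overlapping alternating groups generate the alternating group of the union. Hence the clusters are disjoint, and $K$ permutes them. Let $a(K)$ be the size of the largest cluster, or $0$ if there are none. The \emph{defect} of $K$ is
$$
\df(K)=\min\{n-2m:\ K\text{ contains a copy of }H(m)'\}.
$$
Set $Y=\prod_\Delta S(\Delta)$, the product over all clusters. Since $K$ normalizes $Y$, the set $\tK=KY$ is a group.

\begin{lem}\label{Sat}
The groups $K$ and $\tK$ have the same clusters. If $2m>\max(a(K),8)$, then every copy of $H(m)'$ in $\tK$ fixes the clusters pointwise and lies in $K$.
\end{lem}
\begin{proof}
Squares and commutators of elements of $Y$ lie in $K$. A $3$-cycle $g\in\tK$ preserves each cluster of $K$, so its support is inside a cluster or outside all of them. In the second case take $u\in Y$ with $gu\in K$. Then $g^2=(gu)^2u^{-2}$ is a $3$-cycle in $K$, which is impossible.

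A copy $\Gamma$ of $H(m)'$ is perfect, is transitive on its support, and is generated by elements of cycle type $(3,3)$. Such an element preserves each cluster, since otherwise it would move at least nine points. As $2m>a(K)$, the support of $\Gamma$ misses the clusters. If $g,g'\in\Gamma$ and $gu,g'u'\in K$ with $u,u'\in Y$, then $[g,g']=[gu,g'u'][u,u']^{-1}\in K$. Thus $\Gamma\subset K$.
\end{proof}

Let $\tau$ be a representation of $K$, and let $V=\Ind_K^{S(n)}\tau$. We sample $\lambda$ from $M_V$ in two steps. First we choose an irreducible constituent $\rho$ of $\widetilde\tau=\Ind_K^{\tK}\tau$, with probability proportional to the dimension of its isotypic component. Then we choose $\lambda$ according to the measure defined by $\Ind_{\tK}^{S(n)}\rho$.

The sum of all $k$-cycles of $Y$ is central in the group algebra of $\tK$. It therefore acts in $\rho$ by a real scalar, which we denote by $\gamma_k/k$. The \emph{centering} $c$ is defined by
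\begin{equation}\label{R}
R(x)=x+\frac nx+\sum_{k\ge2}\frac{\gamma_k}{x^k},\qquad
c=\min_{\sqrt n/2\le x\le2\sqrt n}R(x).
\end{equation}

\subsection{The main result: the edge limits of induced representations}

\begin{thm}\label{Main}
Let $K_n\subset S(n)$ be subgroups with $a(K_n)=o(\sqrt n)$, and let $\tau_n$ be arbitrary representations of $K_n$. Define $\lambda$ and $c$ as in Section \ref{Centering}, and set
$$
X^{(n)}=\Bigl(\frac{\lambda_i-c}{n^{1/6}}\Bigr)_{i\ge1}.
$$
\begin{itemize}
\item[a)] The sequence $X^{(n)}$ is tight. Each of its limit laws has the form $\int\Ai_\pp\,P(d\pp)$, where $P$ is a probability measure on $\PP$.
\item[b)] If $\df(K_n)/n^{5/6}\to\infty$, then $X^{(n)}$ converges in law to the Airy point process.
\item[c)] If all $\tau_n$ are trivial, then the condition in b) is also necessary for convergence to the Airy point process.
\end{itemize}
\end{thm}

\subsection{Remarks on Theorem \ref{Main}}

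\subsubsection{}
The centering is deterministic if $Y\subset K$ and $\tau$ is irreducible. In general it is random, but it cancels in the gaps $\lambda_i-\lambda_{i+1}$. Since $|\gamma_k|\le\sum_\Delta|\Delta|^k$, we have $c=2\sqrt n+O(n^{-1}\sum_\Delta|\Delta|^2)$. By the Cauchy--Schwarz inequality, \emph{$c$ can be replaced by $2\sqrt n$ whenever $K_n$ contains $o(n^{4/3})$ cycles of length three}.

\subsubsection{}
By Proposition \ref{Exist} every $\Ai_\pp$ occurs as a limit. The order $\sqrt n$ in the hypothesis cannot be increased. Indeed, for $K=S(a)$ with $a\ge3\sqrt n$ and $\tau=1$, the Pieri rule gives $\lambda_1\ge a$, while $\lambda_2\le(2+o(1))\sqrt n$ in probability. The theorem concerns the edge only. We do not treat the bulk.

\subsubsection{}
The intermediate processes are Pfaffian, with an explicit $2\times2$ matrix kernel. Transition kernels of this kind were found for particular solvable models by Forrester, Nagao and Honner \cite{FNH} and by Sasamoto and Imamura \cite{SI}.

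\begin{prop}\label{Pfaff}
For $0<s<\infty$ the correlation functions of $\Ai_{\sigma,s}$ are $\Pf[\mathbb K(x_i,x_j)]_{i,j=1}^l$, where for $\alpha,\beta\in\{1,2\}$
$$
\mathbb K_{\alpha\beta}(x,y)=\iint\frac{u-v+e_\alpha-e_\beta}{u+v+e_\alpha+e_\beta}\,
g_\alpha(u)g_\beta(v)\,e^{\frac{u^3+v^3}3-xu-yv}\frac{du\,dv}{(2\pi i)^2}.
$$
Here $\re u=\re v=s/4$ and $e_1=-e_2=s/2$. The pair $(g_1,g_2)$ equals $\bigl(1,(s-2u)^{-1}\bigr)$ for $\sigma=+$, and $\bigl((s+2u)^{-1},1\bigr)$ for $\sigma=-$.
\end{prop}

\subsubsection{}
We record three special cases of the theorem.

\begin{prop}\label{Cases}
The sequence $X^{(n)}$ converges to the Airy point process in each of the following situations.
\begin{itemize}
\item[a)] The group $K_n$ is transitive, $a(K_n)=o(\sqrt n)$, and $K_n$ is not conjugate to one of the five groups between $H(n/2)'$ and $H(n/2)$. The representation $\tau_n$ is arbitrary.
\item[b)] The characteristic of $V$ is a plethysm $s_\mu[s_\nu]$, where $|\mu||\nu|=n$ and $3\le|\nu|=o(\sqrt n)$.
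\item[c)] The diagram $\lambda$ is the Robinson--Schensted shape of a uniformly random word of length $n$ in which the letter $i$ occurs exactly $a_i$ times, and $\max a_i=o(\sqrt n)$. Here one can take
$$
c=\min_{x>\max a_i}\Bigl(x+\sum_i\frac{a_i}{x-a_i}\Bigr).
$$
\end{itemize}
\end{prop}

By c), the longest weakly increasing subsequence of a random permutation of such a multiset has $F_2$ fluctuations. For equal multiplicities the first order asymptotics was found by Gerin \cite{Ge}.

\subsubsection{}
The method also applies to Kronecker products, whose limit shape was found in \cite{Bi}.

\begin{prop}\label{Kron}
Fix $C$. Let $\mu,\nu$ be diagrams with $n$ boxes, each with at most $C\sqrt n$ rows and at most $C\sqrt n$ columns. If $\lambda$ has law $M_V$ with $V=\pi^\mu\otimes\pi^\nu$, then $\bigl(\ep(\lambda_i-2\sqrt n)\bigr)_{i\ge1}$ converges to the Airy point process.
\end{prop}

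\subsection{The method: exponential moments and the cycle index}
We express the joint moments of the sums $\sum_ie^{u(\lambda_i-i+1/2)}$ by an exact contour integral. The representation enters this integral only through the cycle index of its character. The approach to the Airy process through such sums goes back to Okounkov \cite{Ok}. The operator that computes them is standard, see Okounkov and Pandharipande \cite{OP}, and nested contour integrals for products of such operators were developed by Borodin and Corwin \cite{BC}. Ahn \cite{Ah} used a closely related formula to prove edge universality for sums of random matrices and for tensor products of representations of $U(N)$.

The main new step is the evaluation of the cycle index of an arbitrary permutation group in the edge regime. We show that the clusters contribute a factor which only moves the edge. Everything else is negligible, except for the elements of a single hyperoctahedral group. This step uses two bounds for primitive groups which rest on the classification of finite simple groups.

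\section{The contour integral representation for the exponential moments}

\subsection{The exact formula}
For nonzero complex numbers $Z_1,W_1,\dots,Z_l,W_l$ set
$$
A_k=\sum_{j=1}^l(W_j^{-k}-Z_j^{-k}),\qquad y_k=\frac{A_k}{(1+A_1)^k}.
$$
For a permutation $g$, let $y(g)$ be the product of the $y_k$ over the lengths $k\ge2$ of its cycles. Define
$$
F_V=\sum_{g\in S(n)}\widehat V(g)\,y(g).
$$
The product $(1+A_1)^nF_V$ is a polynomial in the $A_k$. Since $y$ is a class function, the formula for induced characters gives
\begin{equation}\label{Frob}
\sum_{g\in G}\widehat{\Ind_K^G\tau}(g)\,y(g)=\sum_{g\in K}\widehat\tau(g)\,y(g)
\qquad(K\subset G\subset S(n)).
\end{equation}

\begin{prop}\label{Exact}
Let $\lambda$ have law $M_V$, and let $u_1,\dots,u_l>0$. Then
\begin{multline}\label{exact}
\E\prod_{j=1}^l\sum_{i\ge1}e^{u_j(\lambda_i-i+1/2)}\\
=\oint\det\Bigl[\frac1{Z_i-W_j}\Bigr]e^{\sum_j(Z_j-W_j)}(1+A_1)^nF_V\prod_{j=1}^l\frac{dv_j}{2\pi i},
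\end{multline}
where $Z_j=v_je^{u_j/2}$, $W_j=v_je^{-u_j/2}$, and the $v_j$ run over circles about $0$ with $|Z_j|<|W_{j+1}|$.
\end{prop}
\begin{proof}
Regard a symmetric function $f$ as a polynomial in the power sums $p_k$. Put $q=e^u$, $Z=vq^{1/2}$ and $W=vq^{-1/2}$. Let $\mathcal E_uf$ be the constant term in $v$ of
$$
\exp\Bigl(\sum_{k\ge1}(Z^k-W^k)\frac{p_k}k\Bigr)\,f\bigl(p_k+W^{-k}-Z^{-k}\bigr).
$$
Specialize to $d$ small distinct variables $x_i$. The exponential becomes $\prod_i(1-Wx_i)/(1-Zx_i)$. The residues at $v=\infty$ and at $Z=1/x_i$ give
$$
\mathcal E_u=q^{-d}+(q-1)q^{-d}\sum_{i=1}^d\prod_{j\ne i}\frac{qx_i-x_j}{x_i-x_j}\,T_i,
$$
where $T_i$ replaces $x_i$ by $qx_i$. Writing $s_\lambda$ as a ratio of alternants, we find
$$
\mathcal E_us_\lambda=(q^{1/2}-q^{-1/2})\Bigl(\sum_{i\ge1}q^{\lambda_i-i+1/2}\Bigr)s_\lambda .
$$

Let $p_g$ be the power sum function of the cycle type of $g$, and take
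$$
f=\sum_{g}\widehat V(g)p_g=\sum_\lambda M_V(\lambda)\frac{n!}{\dim\lambda}s_\lambda .
$$
Evaluate $\mathcal E_{u_l}\cdots\mathcal E_{u_1}f$ at $p_1=1$, $p_2=p_3=\dots=0$. At this point $s_\lambda=\dim\lambda/n!$, so we obtain the left side of (\ref{exact}) multiplied by $\prod_j(Z_j-W_j)/v_j$.

On the other hand, the shifts turn $f$ into $(1+A_1)^nF_V$. For $i<j$, the $j$th shift applied to the $i$th exponential produces the factor
$$
\frac{(1-Z_i/Z_j)(1-W_i/W_j)}{(1-Z_i/W_j)(1-W_i/Z_j)},
$$
expanded in powers of $v_i/v_j$. These expansions converge on our circles. Cauchy's determinant identity now gives (\ref{exact}).
\end{proof}

\subsection{The edge scaling}\label{Scaling}
The following setting is fixed until the end of Section 6. We are given real numbers $\gamma_k$, $k\ge2$, with
$$
|\gamma_k|\le ra^{k-1},\qquad r\le n,\qquad a=o(\sqrt n).
$$
In the situation of Theorem \ref{Main}, $a=a(K)$ and $r$ is the number of points in clusters. Since $R(\sqrt n\,v)/\sqrt n\to v+1/v$, the minimum in (\ref{R}) is attained at a point $x_0\sim\sqrt n$. Put $N=x_0^2$. The equation $R'(x_0)=0$ gives
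\begin{equation}\label{N}
N=n+O(ra/\sqrt n),\qquad\text{so that } N\ge n-r/2\text{ for large }n .
\end{equation}

Fix $t_1,\dots,t_l>0$ and put $L=\sum t_j$. Fix lines as in (\ref{nest}) with $\re w_1\ge L+1$. We substitute
$$
u_j=\ep t_j,\qquad Z_j=\sqrt Ne^{\ep z_j},\qquad W_j=\sqrt Ne^{\ep w_j},\qquad|\im\zeta_j|\le\pi/\ep .
$$
Then $A_k=N^{-k/2}\Omega(\ep k)$, where
$$
\Omega(x)=\sum_j(e^{-xw_j}-e^{-xz_j}),\qquad|\Omega(x)|\le Lxe^{-(L+1)x}.
$$
In particular $A_1=O(\ep/\sqrt n)$. For large $n$ we therefore have, uniformly on the contours,
\begin{equation}\label{b}
|y_k|\le b_k:=L\ep k\,e^{-L\ep k}N^{-k/2}\le e^{-L\ep k/2}N^{-k/2}.
\end{equation}
Define $b(g)$ from the $b_k$ in the same way as $y(g)$. Frullani's integral gives
\begin{equation}\label{Frul}
\Psi_{\sigma,s}=\exp\int_0^\infty e^{-sx}\bigl(\Omega(x)^2+\sigma\Omega(2x)\bigr)\frac{dx}{2x}.
\end{equation}

All asymptotic statements below are proved for arbitrary sequences of data. They are therefore uniform in these data.

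\begin{prop}\label{Asym}
Suppose that
$$
F_V=\exp\Bigl(\sum_{k\ge2}\frac{\gamma_kA_k}k\Bigr)\Theta_n(\zeta),
$$
where $\Theta_n$ is bounded uniformly in $n$ and $\zeta$. Suppose also that there are probability measures $P_n$ on $\PP$ such that $\Theta_n-\int\Psi_\pp P_n(d\pp)\to0$ for each $\zeta$. Then
\begin{equation}\label{mom}
\E\prod_{j=1}^l\sum_{i\ge1}e^{\ep t_j(\lambda_i-i+1/2-c)}-\int I_\pp(t_1,\dots,t_l)P_n(d\pp)\to0 .
\end{equation}
\end{prop}
\begin{proof}
We have $(1+A_1)^n=e^{nA_1}(1+O(\ep^2))$. The expression $\prod_j(\ep v_j)\det[1/(Z_i-W_j)]$ is uniformly bounded and tends to $\det[1/(z_i-w_j)]$.

Put $Q(\xi)=R(x_0e^\xi)/\sqrt n$. Multiply (\ref{exact}) by $e^{-\ep Lc}$. The terms in the exponent which involve the $j$th variable add up to
\begin{equation}\label{action}
\int_{W_j}^{Z_j}(R(x)-c)\frac{dx}x=\int_{w_j}^{z_j}\frac{Q(\ep\xi)-Q(0)}{\ep^2}\,d\xi .
\end{equation}
The difference $Q(\xi)-2\cosh\xi$ tends to zero uniformly for $|\re\xi|\le1$, and so do its derivatives in any smaller strip. As $Q'(0)=0$, the expression (\ref{action}) tends to $(z_j^3-w_j^3)/3$.

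For real $x$ the function $\re Q(x+i\phi)$ is even in $\phi$. Comparing it with $2\cosh x\cos\phi$, we get for large $n$
$$
\re Q(x+i\phi)\le Q(0)+Cx^2-\phi^2/5\qquad(|x|\le1/2,\ |\phi|\le\pi).
$$
Hence the real part of (\ref{action}) is at most $C'-t_j(\im\zeta_j)^2/5$. Dominated convergence finishes the proof.
\end{proof}

\subsection{From moments to processes}

\begin{lem}\label{Moments}
Let $P$ be a probability measure on $\PP$, and put $I=\int I_\pp P(d\pp)$. Let $X^{(n)}$ be random non-increasing sequences, and put $U_n(t)=\sum_i\exp(tX^{(n)}_i)$. Suppose that $\E\prod_jU_n(t_j)\to I(t_1,\dots,t_l)$ for all $l$ and all $t_j>0$. Then $X^{(n)}$ converges in law. The limit is the unique law with exponential moments $I$.
\end{lem}
\begin{proof}
The random finite measures $\sum_i\exp(X_i^{(n)})\delta_{X_i^{(n)}}$ are tight in the weak topology, since $\E U_n(1/2)$ and $\E U_n(2)$ are bounded. A subsequential limit comes from a locally finite configuration $\{X_i\}$ that is bounded above. The tails of $U_n(t)$ are controlled by $U_n(t/2)$ and $U_n(2t)$, and all moments are bounded. So the sums $U(t)=\sum_ie^{tX_i}$ have joint moments $I$.

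The substitution $\zeta_j\mapsto\zeta_j/\sqrt t$ in (\ref{I}) shows that $I(t)\sim t^{-3/2}/(2\sqrt\pi)$ and $I(t,t)\sim I(t)^2$ as $t\to0$. Thus $U(t)\to\infty$ in probability, and the configuration is almost surely infinite. Consequently $X^{(n)}$ converges in $\R^\infty$ along the subsequence.

It remains to prove uniqueness. Take $t_1=\dots=t_l=t=l^{-2/3}$ and $\re\zeta_j=2jt$. The determinant in (\ref{I}) equals
$$
t^{-l}\prod_{i<j}\frac{(\zeta_i-\zeta_j)^2}{(\zeta_i-\zeta_j)^2-t^2},
$$
and has modulus at most $(C/t)^l$. Next, $|\Omega(x)|\le tx\sum_{j\le l}e^{-jtx}\le1$, so (\ref{Frul}) gives $|\Psi_\pp|\le el$. Each Gaussian integral is at most $Ct^{-1/2}$. Therefore $I(t,\dots,t)\le(Cl)^l$.

It follows that the number of points in any half-line $[x,\infty)$ has a finite exponential moment. The law of the configuration is then determined by its moment measures, and these are determined by their Laplace transforms $I$.
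\end{proof}

\section{The case of the hyperoctahedral group}

The irreducible representations of $H(m)$ are
$$
\pi^{\mu,\nu}=\Ind_{H(|\mu|)\times H(|\nu|)}^{H(m)}\bigl(\pi^\mu\boxtimes\delta\pi^\nu\bigr),\qquad|\mu|+|\nu|=m,
$$
where $\pi^\mu$ and $\pi^\nu$ are pulled back from symmetric groups. Assume that $2m\le N$. To $\pi=\pi^{\mu,\nu}$ we attach the point $\pp(\pi)=(\sigma,s)\in\PP$ with
\begin{equation}\label{param}
s=\frac1\ep\Bigl(1-\frac{2\max(\mu_1,\nu_1)}N\Bigr).
\end{equation}
We put $\sigma=+$ if $\mu_1\ge\nu_1$, and $\sigma=-$ otherwise.

We use Roichman's bound \cite[Theorem 1]{Ro}. There are absolute constants $q<1$ and $c_0>0$ such that, for $|\mu|>4$ and every permutation $g$ that moves $j$ points,
\begin{equation}\label{Roich}
|\widehat{\pi^\mu}(g)|\le\max\Bigl(q,\frac{\mu_1}{|\mu|},\frac{\mu'_1}{|\mu|}\Bigr)^{c_0j}.
\end{equation}

\begin{prop}\label{Hyper}
If $2m\le N$, then $\sum_{g\in H(m)}b(g)\le e$. For each fixed $\zeta$,
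$$
\sum_{g\in H(m)}\widehat\pi(g)y(g)-\Psi_{\pp(\pi)}\to0
$$
uniformly in $m$ and in the irreducible representation $\pi$.
\end{prop}
\begin{proof}
An element of $H(m)$ is a product of signed cycles of pairs. A positive cycle of length $k$ consists of two $k$-cycles of points, and a negative one consists of one $2k$-cycle. Positive cycles of length one are trivial, and we omit them throughout.

Let $\kappa$ be the conjugacy class with $\kappa_k^\pm$ cycles of length $k$ and sign $\pm$. Put $j=\sum k\kappa^\pm_k$. The class has $2^j\fall mj/\prod(2k)^{\kappa_k^\pm}\kappa_k^\pm!$ elements. Hence
\begin{equation}\label{classes}
\sum_g\widehat\pi(g)y(g)=\sum_\kappa\widehat\pi(\kappa)\frac{\fall mj}{m^j}\prod_{k,\pm}\frac{(\eta_k^\pm)^{\kappa_k^\pm}}{\kappa_k^\pm!},
\end{equation}
where $\eta_k^+=(2m)^ky_k^2/(2k)$ and $\eta_k^-=(2m)^ky_{2k}/(2k)$. By (\ref{b}),
\begin{equation}\label{eta}
|\eta_k^+|+|\eta_k^-|\le(2m/N)^kL\ep\,e^{-L\ep k}.
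\end{equation}
The same holds with $b$ in place of $y$. The sum of the right side over $k$ is at most $1$, which proves the first assertion.

For the second assertion we may pass to subsequences. If $2m/N$ stays below a constant smaller than $1$, then (\ref{classes}) is $1+O(\ep)$ and $s\to\infty$. So assume $2m\sim N$.

Call a class \emph{$D$-regular} if it has at most $D$ cycles, all with $1/D\le\ep k\le D$. By (\ref{eta}), the remaining classes contribute an amount which is uniformly small for large $D$. This stays true if the coefficients $\widehat\pi(\kappa)\fall mj/m^j$ are replaced by any numbers of modulus at most $1$. On $D$-regular classes $j=O(n^{1/6})$, so $\fall mj/m^j\to1$. It suffices to find $\widehat\pi(g)$ for $D$-regular $g\ne1$. There are two cases.

\emph{Case 1: $\mu_1,\mu_1',\nu_1,\nu_1'\le(1-2\alpha)m$ for a fixed $\alpha>0$.} The value $\widehat\pi(g)$ is an average over the sets $S$ of $|\mu|$ pairs. A term vanishes unless each cycle of $g$ lies in $S$ or in its complement. Fix a cycle, of length $k\to\infty$. If $|\mu|\le(1-\alpha)m$, it lies in $S$ with probability at most $(1-\alpha)^k$. If $|\mu|>(1-\alpha)m$, the terms in which it lies in $S$ tend to zero by (\ref{Roich}). The complement is treated in the same way. Thus $\widehat\pi(g)\to0$ and (\ref{classes}) tends to $1$. This is the assertion, because $s\to\infty$.

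\emph{Case 2: one of these four numbers equals $\ell=m-d$, where $d=o(m)$.} Tensoring with the four linear characters of $H(m)$ permutes the four numbers transitively. Suppose first that $\ell=\mu_1$, and let $\bar\mu$ be $\mu$ without its first row. Then $\pi$ is a constituent of
$$
\pi_0=\Ind_{H(\ell)\times H(d)}^{H(m)}(1\boxtimes\pi^{\bar\mu,\nu}).
$$
The hook formula gives
$$
\frac{\dim\pi}{\dim\pi_0}=\prod_{i\le d}\Bigl(1+\frac{\bar\mu_i'}{\ell-i+1}\Bigr)^{-1}\ge e^{-d/(\ell-d)}\to1 .
$$
Therefore $\widehat\pi-\widehat\pi_0\to0$ uniformly.

The value $\widehat\pi_0(g)$ is an average over the sets $S$ of $d$ pairs. A set that misses the support of $g$ contributes $1$. Any other contributing set contains a whole cycle, and this has probability at most $Dd/m$. So $\widehat\pi(g)=(\ell/m)^j+o(1)$. In general we obtain $\widehat\pi(g)=\chi(g)(\ell/m)^j+o(1)$, where $\chi$ is a linear character.

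Let $\chi_k^\pm$ be the value of $\chi$ on a cycle of length $k$ and sign $\pm$. Then (\ref{classes}) equals
$$
\exp\Bigl(\sum_k\Bigl(\frac{2\ell}N\Bigr)^k\,\frac{\chi_k^+\Omega(\ep k)^2+\chi_k^-\Omega(2\ep k)}{2k}\Bigr)+o(1).
$$
We may assume that $(1-2\ell/N)/\ep$ converges in $[0,\infty]$. If $\ell=\mu_1$, then $\chi_k^\pm=1$. If $\ell=\nu_1$, then $\chi_k^\pm=\pm1$. In both cases the exponent is a Riemann sum for (\ref{Frul}). If $\ell=\mu_1'$ or $\ell=\nu_1'$, there is an additional factor $(-1)^{k-1}$. The sums over even and odd $k$ then cancel in the limit, and again $s\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Exist}]
Take $\gamma_k=0$, so that $N=n$ and $c=2\sqrt n$. Apply (\ref{Frob}) and Proposition \ref{Hyper} with $\pi=1$ or $\pi=\delta$. Then apply Proposition \ref{Asym} and Lemma \ref{Moments}.
\end{proof}

Lemma \ref{Moments} also shows that $\Ai_\pp$ is continuous in $\pp$, so the mixtures in Theorem \ref{Main} are well defined.

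\section{The reduction of an arbitrary subgroup to the hyperoctahedral group}

In this section $K\subset S(n)$ satisfies $a=a(K)=o(\sqrt n)$, and its clusters cover $r$ points. We use the following known facts.
\begin{itemize}
\item A primitive group of degree $d$ which does not contain $A(d)$ has order less than $50d^{\sqrt d}$, see Mar\'oti \cite[Corollary 1.1]{Mar}.
\item Every nontrivial element of such a group moves at least $2(\sqrt d-1)$ points, see Liebeck and Saxl \cite[Corollary 3]{LS}.
\item A subdirect product of finitely many non-abelian finite simple groups is a direct product of full diagonal subgroups, taken over the classes of a partition of the factors. This is Scott's lemma \cite[p.~328]{Sc}.
\end{itemize}

\subsection{An invariant partition}

\begin{lem}\label{Cells}
The points moved by $K$ admit a $K$-invariant partition into pairs and \emph{large cells}, with the following properties. Let $\Delta$ be a large cell, let $d=|\Delta|$, and let $G_\Delta$ be the group induced on $\Delta$ by its stabilizer. Then $\Delta$ has one of five types, and $K$ preserves the types.
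\begin{itemize}
\item[(i)] $\Delta$ is a cluster. Every cluster is a cell of this type.
\item[(ii)] $3\le d<36$.
\item[(iii)] $d\ge36$, and $G_\Delta$ is primitive and does not contain $A(\Delta)$.
\item[(iv)] $\Delta$ is a grid of size $p\times k$ with $p\ge36$ and $k\ge3$, and $G_\Delta\subset S(p)\times S(k)$.
\item[(v)] $d\ge36$. We call these cells \emph{passive}.
\end{itemize}
An element of $K$ which preserves each passive cell and fixes all other points is the identity.
\end{lem}
\begin{proof}
In each nontrivial orbit outside the clusters, choose a system of minimal blocks of size at least two. A block may be the whole orbit. The groups induced on the blocks are primitive. Call a block \emph{giant} if it has at least $36$ points and its group contains the alternating group. The other blocks become pairs or cells of types (ii) and (iii).

Let $K_0$ consist of the elements which preserve each giant block and fix all other points. This is a normal subgroup of $K$. So on a giant block $\Delta$ it induces either the trivial group or a group containing $A(\Delta)$. We declare the blocks of the first kind passive. This gives the last assertion.

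The commutator subgroup $K_0'$ is a subdirect product of the groups $A(\Delta)$ over the remaining giant blocks. Apply Scott's lemma, and recall that $\operatorname{Aut}A(p)=S(p)$ for $p>6$. These blocks fall into classes. A class of $k$ blocks of size $p$ forms a grid $\{1,\dots,p\}\times\{1,\dots,k\}$, on which one simple factor $A(p)$ of $K_0'$ acts through the first coordinate.

Since $K_0'$ is normal, $K$ permutes the grids. It maps blocks to blocks. It also permutes the rows $\{x\}\times\{1,\dots,k\}$, because a row is the set of all points with a given stabilizer in $K_0'$. The value $k=1$ does not occur outside the clusters. If $k=2$, we take the rows as pairs. If $k\ge3$, the grid is a cell of type (iv).
\end{proof}

Extend the pairs of Lemma \ref{Cells} in any way to $m=\lfloor(n-r)/2\rfloor$ disjoint pairs outside the clusters. Let $B$ be the corresponding copy of $H(m)$. Let $K^\circ$ be the set of those $h\in K$ which act trivially on every cluster that they preserve. Let $\iota(h)$ be the number of clusters not preserved by $h$.

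\begin{prop}\label{Negl}
If $N\ge n-r$ and $N\sim n$, then
$$
\sum_{h\in K^\circ\setminus B}2^{\iota(h)}b(h)\to0 .
$$
\end{prop}
\begin{proof}
For a large cell put $\beta_\Delta=2|G_\Delta|N^{-d/2}$, where the factor $|G_\Delta|$ is omitted if $\Delta$ is passive. For cells of types (ii)--(iv) put $\alpha_\Delta=\sum_{1\ne g\in G_\Delta}b(g)$. We claim that
\begin{equation}\label{ab}
\beta:=\sum\beta_\Delta\to0,\qquad\alpha:=\sum\alpha_\Delta\to0 .
\end{equation}

For the first relation it suffices to show that $\beta_\Delta=O(N^{-3/2})$. For type (i) this holds because $d!N^{-d/2}$ decreases for $3\le d\le a$. For types (ii) and (v) it is clear. For type (iii) we use $|G_\Delta|\le50N^{\sqrt d}$. For type (iv) we use $|G_\Delta|\le N^{p+k}\le N^{13d/36}$.

For the second relation it suffices to show that $\alpha_\Delta=o(d/n)$ uniformly. For type (ii), (\ref{b}) gives $\alpha_\Delta=O(\ep/n)$.

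For type (iii) we have $d\le n-r\le N$. The two bounds for primitive groups and (\ref{b}) give
$$
\alpha_\Delta\le50N(d/N)^{\sqrt d}e^{-L\ep(\sqrt d-1)}=O(N^{-2}).
$$
Indeed, $(d/N)^{\sqrt d}$ is at most $N^{-3}$ for $d\le\sqrt N$, and at most $2^{-N^{1/4}}$ for $\sqrt N\le d\le N/2$. For $d\ge N/2$ the exponential factor is smaller than any power of $N^{-1}$.

For type (iv), consider an element of $S(p)\times S(k)$ whose components move $i$ and $j$ points. It moves at least $\max(3i,36j)\ge9i/4+9j$ points of the grid. There are at most $p^ik^j$ such elements. Hence
$$
\alpha_\Delta\le\sum_{(i,j)\ne(0,0)}(pN^{-9/8})^i(kN^{-9/2})^j=O(dN^{-9/8}).
$$
This proves (\ref{ab}).

For $h\in K^\circ$ let $h_2\in B$ be its restriction to the pairs of Lemma \ref{Cells}. The \emph{record} of $h$ consists of the permutation which it induces on the set of large cells, together with its action on the points of the non-passive large cells. By Lemma \ref{Cells}, $h$ is determined by $h_2$ and its record.

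Define the weight of a record as a product. Each cell which is not preserved contributes $2N^{-d/2}$, and each preserved cell of type (ii)--(iv) contributes $b(h|_\Delta)$. By (\ref{b}), $2^{\iota(h)}b(h)$ is at most $b(h_2)$ times this weight.

The elements of $K$ induce at most $|G_\Delta|$ bijections from $\Delta$ onto a given cell. The cells which are not preserved form cycles of lengths $j\ge2$. Therefore the total weight of all nontrivial records is at most
$$
\exp\Bigl(\alpha+\sum_{j\ge2}\frac{\beta^j}j\Bigr)-1=o(1).
$$
If the record is trivial and $h\notin B$, then $h$ moves points of a passive cell, so $b(h)\le b(h_2)/N$. It remains to sum over $h_2$, using $\sum_{g\in B}b(g)\le e$.
\end{proof}

\subsection{The contribution of the clusters}

\begin{prop}\label{Factor}
Assume that $Y\subset K$. Let $\rho$ be an irreducible representation of $K$, define $\gamma_k$ as in Section \ref{Centering}, and put $V=\Ind_K^{S(n)}\rho$. Then, uniformly on the contours,
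$$
F_V=\exp\Bigl(\sum_{k\ge2}\frac{\gamma_kA_k}k\Bigr)\Bigl(\sum_{h\in K\cap B}\widehat\rho(h)y(h)+o(1)\Bigr).
$$
\end{prop}
\begin{proof}
For a cluster $\Delta$ of size $d$, consider the operator
$$
F_\Delta=\sum_{g\in S(\Delta)}y(g)\rho(g).
$$
Let $C_\Delta$ be the part of this sum in which $g$ is a single nontrivial cycle. All these operators commute, and $\|C_\Delta\|\le\sum_{k\ge2}d^kb_k/k=O(\ep d^2/n)$.

Expand $\exp C_\Delta$ as a sum over tuples of cycles. The tuples of pairwise disjoint cycles give exactly $F_\Delta$. Every other tuple contains two cycles with a common point. Hence
$$
\|F_\Delta-\exp C_\Delta\|=O\Bigl(d\Bigl(\sum_{k\ge2}d^{k-1}b_k\Bigr)^2\Bigr)=O\Bigl(\frac{\ep^2d^3}{n^2}\Bigr).
$$
These errors add up to $O(\ep^2a^2/n)=o(1)$. Moreover, $|y_k-A_k|=O(k|A_1|b_k)$ for $k\le a$, so
$$
\sum_\Delta C_\Delta=\sum_{k\ge2}\frac{\gamma_ky_k}k=\sum_{k\ge2}\frac{\gamma_kA_k}k+O\Bigl(\frac{\ep^2a}{\sqrt n}\Bigr).
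$$
The product $\Pi=\prod_\Delta F_\Delta$ commutes with $\rho(K)$ and is therefore a scalar. We have shown that $\Pi=(1+o(1))\exp\sum_k\gamma_kA_k/k$.

Each element of $K$ can be written uniquely as $hu$, where $h\in K^\circ$ and $u\in Y$ is supported on the clusters preserved by $h$. The supports of $h$ and $u$ are disjoint. Hence
$$
\sum_{g\in K}y(g)\rho(g)=\Pi\sum_{h\in K^\circ}y(h)\rho(h)\prod_{\Delta:\ h\Delta\ne\Delta}F_\Delta^{-1}.
$$
For large $n$ we have $\|F_\Delta^{-1}\|\le2$. Take normalized traces, and apply (\ref{Frob}), (\ref{N}) and Proposition \ref{Negl}.
\end{proof}

\section{Proof of Theorem \ref{Main}}

We suppress the index $n$, and we construct $B\cong H(m)$ from the group $\tK$. Put $K_2=\tK\cap B$.

\subsection{Proof of a)}
Condition on $\rho$. Let $\pi$ be an irreducible constituent of $\Ind_{K_2}^B(\rho|_{K_2})$, chosen with probability proportional to the dimension of its isotypic component. By (\ref{Frob}),
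$$
\sum_{h\in K_2}\widehat\rho(h)y(h)=\E\sum_{g\in B}\widehat\pi(g)y(g).
$$
Propositions \ref{Factor} and \ref{Hyper} verify the hypotheses of Proposition \ref{Asym}, with $P_n$ equal to the conditional law of $\pp(\pi)$.

The convergence in (\ref{mom}) is uniform in $\rho$, so we can average over $\rho$. Thus (\ref{mom}) holds with the random centering $c$, and with $P_n$ the unconditional law of $\pp(\pi)$. Every subsequence contains a further one along which $P_n$ converges weakly to some $P$. Along it, $X^{(n)}$ converges to $\int\Ai_\pp P(d\pp)$ by Lemma \ref{Moments}. \qed

Note that, unconditionally, $\pi$ is a random constituent of $\Ind_{K_2}^B(\widetilde\tau|_{K_2})$.

\subsection{Proof of b)}
Suppose that $P_n$ does not converge to the point mass at $s=\infty$. Along a subsequence we then have $P_n(s\le\Lambda)\ge p_0$, with constants $\Lambda\ge1$ and $p_0>0$. We show that $\df(K)=O(n^{5/6})$ along this subsequence.

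Put $d=\lceil\Lambda\ep n\rceil$. Suppose that $\pi=\pi^{\mu,\nu}$ has $s\le\Lambda$. Then (\ref{N}) and (\ref{param}) give
$$
n-r\ge2m\ge2\max(\mu_1,\nu_1)\ge N(1-\Lambda\ep)\ge(n-r/2)(1-\Lambda\ep).
$$
Hence $r\le2d$ and $\max(\mu_1,\nu_1)\ge m-d$. Every such $\pi$ occurs in $\Ind_{H(m-d)}^{H(m)}(1\oplus\delta)$, which has dimension at most $2n^d$.

By Frobenius reciprocity, the probability of a given $\pi$ is at most $(\dim\pi)^2/[B:K_2]$. Therefore, for large $n$,
\begin{equation}\label{index}
[B:K_2]\le\frac{4n^{2d}}{p_0}<\binom m{13d}.
\end{equation}
The second inequality holds because $m/d$ has order $n^{1/6}$.

For large $m$ and $j\le m/4$, a subgroup of $S(m)$ of index less than $\binom mj$ contains the alternating group of a set of more than $m-j$ points \cite[Theorem 5.2B]{DM}. So the image of $K_2$ in $S(m)$ contains $A(J)$, where $J$ is a set of $m_1>m-13d$ pairs.

The sign changes in $K_2$ which are supported on $J$ form an $A(J)$-invariant subgroup of $\mathbb Z_2^J$. By (\ref{index}) its index is $2^{o(m_1)}$, so it contains a non-constant vector. Adding to this vector its image under a suitable $3$-cycle, we get a vector with exactly two nonzero entries. Thus $K_2$ contains all even sign changes on $J$.

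The preimage of $A(J)$ in $K_2$ acts on the pairs outside $J$ by sign changes only. Its commutator subgroup is therefore supported on $J$, lies in $H(m_1)'$, and maps onto $A(J)$. We conclude that $H(m_1)'\subset K_2$. By Lemma \ref{Sat} this group lies in $K$, and $\df(K)\le r+1+26d=O(n^{5/6})$. \qed

\subsection{Proof of c)}
Let $\tau$ be trivial. Suppose that, along a subsequence, $K$ contains a copy $\Gamma$ of $H(m_1)'$ with $n-2m_1\le\Lambda n^{5/6}$, and $P_n\to P$. By Lemma \ref{Sat}, $r\le\Lambda n^{5/6}$ and $\Gamma$ commutes with $Y$. Hence the permutation representation $\widetilde\tau$ is trivial on $\Gamma$.

By (\ref{N}) we have $N=n(1+o(\ep))$ for every $\rho$. Replacing $N$ by $n$ in (\ref{param}) therefore does not change $P$. Apply Proposition \ref{Hyper} with $N=n$, $l=1$ and real $\zeta$:
$$
\int\Psi_\pp P(d\pp)=\lim\sum_{h\in K_2}\widehat{\widetilde\tau}(h)y(h).
$$
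All terms on the right are nonnegative. Keep only the identity and the positive cycles of odd length in $\Gamma$. Those among them which lie outside $B$ are negligible by Proposition \ref{Negl}. We obtain
$$
\int\Psi_\pp P(d\pp)\ge1+\frac14\int_0^\infty e^{-\Lambda x}\Omega(x)^2\frac{dx}x>1 .
$$
So $P(s<\infty)>0$.

It remains to distinguish the mixture from the Airy process. For $l=1$ we have $\Psi_{\sigma,s}=1+\sigma t/(2\zeta+s-\sigma t)$, and a Gaussian integration gives
$$
\frac{I_{\sigma,s}(t)}{I_\infty(t)}=1+\sigma t\int_0^\infty e^{-x^2/t-sx+\sigma tx}dx .
$$
Let $s<\infty$. For $\sigma=-$ this ratio lies in $(0,1)$, and for $\sigma=+$ it tends to infinity as $t\to\infty$. If $P(\sigma=+,\,s<\infty)>0$, the $P$-average of the ratio is unbounded in $t$, by Fatou's lemma. Otherwise the average is less than $1$. In both cases the mixture differs from $\Ai_\infty$. \qed

\section{Proof of Propositions \ref{Pfaff}, \ref{Cases} and \ref{Kron}}

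\subsection{Proof of Proposition \ref{Pfaff}}
Formula (\ref{exact}) extends analytically to $\re u_j>0$. Take Fourier coefficients in $\im u_j$. We find that the probability that the set $\{\lambda_i-i+1/2\}$ contains distinct half-integers $k_1,\dots,k_l$ equals
$$
\oint\det\Bigl[\frac1{Z_i-W_j}\Bigr](1+A_1)^nF_V\prod_je^{Z_j-W_j}\frac{W_j^{k_j-1/2}}{Z_j^{k_j+1/2}}\frac{dZ_jdW_j}{(2\pi i)^2},
$$
where $|W_1|<|Z_1|<|W_2|<\dots$. For $i\ne j$, the residue at $Z_i=W_j$ depends on $W_j$ only through the factor $W_j^{k_j-k_i-1}$, whose integral vanishes. We may therefore move all the $W$-circles inside all the $Z$-circles.

Take $V$ as in Proposition \ref{Exist}, and put
$$
k_j=2\sqrt n+x_j/\ep,\qquad Z_j=\sqrt ne^{\ep z_j},\qquad W_j=\sqrt ne^{\ep w_j}.
$$
Now $z_j$ and $w_j$ are independent variables with $\re z_j=-\re w_j=s/4$. With $T=1+\sum(|z_j|+|w_j|)$ we have
$$
|\Omega(x)|^2+|\Omega(2x)|\le Ce^{sx/2}\min(1,Tx),\qquad(2m/n)^k\le e^{-(s-o(1))\ep k}.
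$$
Also $A_1=O(n^{-1/2})$. So (\ref{classes}) shows that $F_V$ is bounded by a fixed polynomial in $T$, and that it tends to $\Psi_{\sigma,s}$.

The factor $(1+A_1)^ne^{-nA_1}$ is bounded and tends to $1$. The exponent in $z_j$ is $2\ep^{-3}(\sinh\ep z_j-\ep z_j)-x_jz_j$. It tends to $z_j^3/3-x_jz_j$, and its real part is at most $C-(\im z_j)^2/C$. The same holds for $-w_j$. The rescaled correlation functions thus converge, locally uniformly, to
$$
\int\det\Bigl[\frac1{z_i-w_j}\Bigr]\Psi_{\sigma,s}\prod_je^{(z_j^3-w_j^3)/3-x_j(z_j-w_j)}\frac{dz_jdw_j}{(2\pi i)^2}.
$$
These are the correlation functions of $\Ai_{\sigma,s}$, because the numbers of points in bounded sets have bounded moments.

Put $\xi_{2j-1}=z_j+s/2$ and $\xi_{2j}=-w_j-s/2$. Cauchy's identity gives
$$
\det\Bigl[\frac1{z_i-w_j}\Bigr]\Psi_{\sigma,s}=\prod_jg_1(z_j)g_2(-w_j)\prod_{i<j\le2l}\frac{\xi_i-\xi_j}{\xi_i+\xi_j}.
$$
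By Schur's identity the last product equals $\Pf[(\xi_i-\xi_j)/(\xi_i+\xi_j)]$. Integrating the expansion of this Pfaffian term by term proves the proposition. \qed

\subsection{Proof of Proposition \ref{Cases}}
In each case we check that $\df(K)\ge n/2$ for large $n$, and apply Theorem \ref{Main}~b).

a) Suppose that $K$ contains a copy $\Gamma$ of $H(m)'$ with $2m>n/2$. By Lemma \ref{Sat} and transitivity, $K$ has no clusters, and so it has no $3$-cycles. The supports of the $K$-conjugates of $\Gamma$ cover all points and intersect pairwise.

Suppose that two conjugates assign different partners to a point $x$. Then they contain two double sign changes whose supports meet only in $x$. The commutator of these elements is a $3$-cycle, which is impossible. Thus the pairs of all the conjugates form a single $K$-invariant partition, and $K\subset H(n/2)$. The conjugates of $\Gamma$ generate a subgroup of $H(n/2)'$ which maps onto $A(n/2)$ and contains a double sign change. This subgroup is all of $H(n/2)'$, contrary to the hypothesis.

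b) The representation is induced from an irreducible representation of $S(|\nu|)\wr S(|\mu|)$. Every point lies in a cluster, so Lemma \ref{Sat} gives the bound on the defect.

c) The shape has law $M_V$, where $V$ is induced from the trivial representation of $\prod_iS(a_i)$. All orbits have size $o(\sqrt n)$, which gives the bound on the defect. We have $\gamma_k=\sum_{i:\,a_i\ge3}\fall{a_i}k$. Replacing this by $\sum_ia_i^k$ changes $R$ by $O(1)$ on $[\sqrt n/2,2\sqrt n]$. The function so obtained is $x+\sum_ia_i/(x-a_i)$. It is convex for $x>\max a_i$ and has its minimum at a point $x\sim\sqrt n$. \qed

\subsection{Proof of Proposition \ref{Kron}}
Take $\gamma_k=0$, so that $N=n$. Write $\phi=\widehat{\pi^\mu}$. By Proposition \ref{Asym}, Lemma \ref{Moments} and the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{kr}
\sum_{g\ne1}\phi(g)^2b(g)\to0 .
\end{equation}

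We first bound the sum of $\phi^2$ over $S(j)$. Let $\ell=\lfloor C\sqrt n\rfloor$, and let $\kappa\subset\mu$ have $j$ boxes. By Okounkov and Olshanski \cite[Theorems 8.1 and 11.1]{OO},
$$
\frac{\dim\mu/\kappa}{\dim\mu}=\frac1{\fall nj}\sum_T\prod_{(p,q)\in\kappa}\bigl(\mu_{T(p,q)}-q+p\bigr),
$$
where $T$ runs over the reverse semistandard tableaux of shape $\kappa$ with entries at most $\ell$. Each factor has modulus at most $2\ell$. By the hook-content formula there are at most $(2\ell)^j\dim\kappa/j!$ tableaux. Since $\fall nj\ge(n/e)^j$, orthogonality of characters gives
$$
\sum_{g\in S(j)}\phi(g)^2=j!\sum_{|\kappa|=j}\Bigl(\frac{\dim\mu/\kappa}{\dim\mu}\Bigr)^2\le C_1^j,\qquad C_1=(4eC^2)^2 .
$$
So the permutations which move exactly $j$ points contribute at most $\binom njn^{-j/2}C_1^j$ to (\ref{kr}). For $j\ge2eC_1\sqrt n$ this is at most $2^{-j}$.

For smaller $j$ we use the bound of F\'eray and \'Sniady \cite[Theorem 1]{FS}:
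$$
|\phi(g)|\le\Bigl(\frac{C_0\max(\mu_1,\mu_1',|g|)}n\Bigr)^{|g|}.
$$
Here $C_0$ is an absolute constant, and $|g|$ is the least number of transpositions with product $g$. In our range the bound gives $\phi(g)^2\le(C_2/n)^{|g|}$. The corresponding part of (\ref{kr}) is at most
$$
\exp\Bigl(\sum_{k\ge2}\frac{n^k}k\Bigl(\frac{C_2}n\Bigr)^{k-1}b_k\Bigr)-1=O(\ep).
$$
This proves (\ref{kr}). \qed

\begin{thebibliography}{99}
\bibitem{Ah} A. Ahn, Airy point process via supersymmetric lifts. Probab. Math. Phys. 3 (2022).
\bibitem{BDJ} J. Baik, P. Deift, K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations. J. Amer. Math. Soc. 12 (1999).
\bibitem{BR} J. Baik, E. Rains, The asymptotics of monotone subsequences of involutions. Duke Math. J. 109 (2001).
\bibitem{Bi} P. Biane, Representations of symmetric groups and free probability. Adv. Math. 138 (1998).
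\bibitem{BC} A. Borodin, I. Corwin, Macdonald processes. Probab. Theory Related Fields 158 (2014).
\bibitem{BOO} A. Borodin, A. Okounkov, G. Olshanski, Asymptotics of Plancherel measures for symmetric groups. J. Amer. Math. Soc. 13 (2000).
\bibitem{DM} J. Dixon, B. Mortimer, Permutation groups. Springer, 1996.
\bibitem{FS} V. F\'eray, P. \'Sniady, Asymptotics of characters of symmetric groups related to Stanley character formula. Ann. of Math. 173 (2011).
\bibitem{FNH} P. Forrester, T. Nagao, G. Honner, Correlations for the orthogonal-unitary and symplectic-unitary transitions at the hard and soft edges. Nuclear Phys. B 553 (1999).
\bibitem{Ge} L. Gerin, The Ulam--Hammersley problem for multiset permutations. Math. Proc. Cambridge Philos. Soc. 177 (2024).
\bibitem{GH} A. Guionnet, J. Huang, Rigidity and edge universality of discrete $\beta$-ensembles. Comm. Pure Appl. Math. 72 (2019).
\bibitem{Jo} K. Johansson, Discrete orthogonal polynomial ensembles and the Plancherel measure. Ann. of Math. 153 (2001).
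\bibitem{KPS} J. Kempe, L. Pyber, A. Shalev, Permutation groups, minimal degrees and quantum computing. Groups Geom. Dyn. 1 (2007).
\bibitem{LS} M. Liebeck, J. Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces. Proc. London Math. Soc. 63 (1991).
\bibitem{Mac} I. G. Macdonald, Symmetric functions and Hall polynomials, 2nd ed. Oxford University Press, 1995.
\bibitem{Mar} A. Mar\'oti, On the orders of primitive groups. J. Algebra 258 (2002).
\bibitem{Ok} A. Okounkov, Random matrices and random permutations. Internat. Math. Res. Notices (2000), no. 20.
\bibitem{OO} A. Okounkov, G. Olshanski, Shifted Schur functions. St. Petersburg Math. J. 9 (1998).
\bibitem{OP} A. Okounkov, R. Pandharipande, Gromov--Witten theory, Hurwitz theory, and completed cycles. Ann. of Math. 163 (2006).
\bibitem{Ro} Y. Roichman, Upper bound on the characters of the symmetric groups. Invent. Math. 125 (1996).
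\bibitem{SI} T. Sasamoto, T. Imamura, Fluctuations of the one-dimensional polynuclear growth model in half-space. J. Stat. Phys. 115 (2004).
\bibitem{Sc} L. Scott, Representations in characteristic $p$. Proc. Sympos. Pure Math. 37 (1980).
\bibitem{Sn} P. \'Sniady, Gaussian fluctuations of characters of symmetric groups and of Young diagrams. Probab. Theory Related Fields 136 (2006).
\bibitem{St} E. Strahov, The $z$-measures on partitions, Pfaffian point processes, and the matrix hypergeometric kernel. Adv. Math. 224 (2010).
\bibitem{Xu} J. Xu, Airy limit for the Jack process and topological expansion. arXiv:2609.03532.
\end{thebibliography}
\end{document}
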